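\documentclass[a4paper, leqno, oneside]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{claim}{Claim}

\begin{document}

\title[]{Hamilton circles in highly connected graphs without a large induced star}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $r$ there is a $k$ such that every $k$-connected locally finite graph without an induced $K_{1,r}$ has a Hamilton circle, however many ends it has.
In particular, highly connected locally finite claw-free graphs are Hamiltonian.
The special case of line graphs answers a question of Diestel.
\end{abstract}
\maketitle

\section{Introduction}

A cycle can pass through all vertices of an infinite graph only if it is allowed to pass through infinity as well.
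For a connected locally finite graph $G$ this is made precise by the compact space $|G|$ that consists of $G$ and its ends~\cite{diestel_buch, diestel_arx}.
A \textit{circle} is a homeomorphic image of $S^1$ in $|G|$, and a \textit{Hamilton circle} is a circle that contains all vertices, and hence all ends.

Limits of Hamilton cycles of finite graphs usually fail to be circles, because they visit some ends more than once.
When Georgakopoulos~\cite{agelos} extended Fleischner's theorem, he controlled the visits to the ends by end-devouring rays, which were studied further by Gollin and Heuer~\cite{GH}.
He also conjectured that the line graph of every locally finite $4$-edge-connected graph has a Hamilton circle.
Diestel~\cite[Problem~4.16]{diestel_arx} asked whether any connectivity at all forces Hamilton circles in locally finite line graphs.
Extending work of Brewster and Funk~\cite{BF}, Lehner~\cite{lehner} found such circles in the line graphs of $6$-edge-connected graphs with at most countably many ends.

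A graph is \textit{$K_{1,r}$-free} if it has no induced $K_{1,r}$, and \textit{claw-free} if this holds for $r=3$.
Line graphs are claw-free, and for finite graphs Ryj\'a\v{c}ek proved the following.

\begin{proposition}\cite{ryjacek}
Every finite $7$-connected claw-free graph has a Hamilton cycle.
\end{proposition}

Infinite claw-free graphs are known to have Hamilton circles under additional local assumptions, such as connected neighbourhoods~\cite{HLP, heuer} or further forbidden induced subgraphs~\cite{HS}.
We show that high connectivity alone suffices, and that the claw may be replaced by any star.

\begin{theorem}\label{main}
For every $r\geq 3$ there is a $k$ such that every edge of every $k$-connected locally finite $K_{1,r}$-free graph lies on a Hamilton circle.
\end{theorem}

This answers Diestel's question, and it applies equally to line graphs of hypergraphs of bounded rank.
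Adding an edge to a $K_{1,r}$-free graph leaves it $K_{1,r+1}$-free.
So for sufficiently large connectivity any two vertices are joined by an arc through all vertices and ends.
In a graph with one end this arc consists of two disjoint rays with prescribed start vertices that cover the whole graph.
Our value of $k$ is very large, and we do not settle Georgakopoulos's conjecture.

For $r\geq4$ even the finite case of Theorem~\ref{main}, which goes back to a question of Jackson and Wormald~\cite{JW}, is recorded as open by Kaiser and Vr\'ana~\cite{KV}.
That case also follows from Chv\'atal's toughness conjecture, a proof of which has recently been announced~\cite{tough}.
Our proof covers finite graphs and uses neither this result nor the proposition.
Its main difficulty is that uncountably many ends cannot be treated one at a time.
Instead we separate any two passages through a part of the graph at all ends at once, by fixing only finitely many edges.

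At the beginning of Section~3 we show that no graph with an edge, other than a star, can take the place of $K_{1,r}$.

\section{Preliminaries}

We follow~\cite{diestel_buch} for notation and for standard results, among them the theorems of Hall, K\"onig and Menger and the fact that a finite $2n$-edge-connected multigraph has $n$ edge-disjoint spanning trees.
We also use the matroid union and matroid intersection theorems.
Graphs are simple, multigraphs may have loops, and paths are finite.
Both classes of a \textit{bipartition} are non-empty.
An end \textit{lives} in a vertex set if all its rays have a tail there.

\begin{lemma}\label{top}\cite[Ch.~8]{diestel_buch}
Let $C$ be a spanning subgraph of a connected locally finite graph $G$.
\begin{enumerate}
\item[(i)] If $C$ meets every non-empty finite cut, then its closure in $|G|$ is arc-connected.
\item[(ii)] If $C$ meets every finite cut in an even number of edges, then $E(C)$ is a disjoint union of edge sets of circles.
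\item[(iii)] An arc from a vertex on one side of a finite cut to an end living in the other side contains an edge of the cut.
\end{enumerate}
\end{lemma}

We need two theorems on finite graphs with a distinguished set of vertices, the \textit{terminals}.
The first is due to Hind and Oellermann and the second to West and Wu; see also~\cite{CK} and~\cite{DMP}, respectively.

\begin{lemma}\label{HO}\cite{HO}
Suppose that the terminals of a finite graph are independent and that no set of fewer than $\lambda$ non-terminals separates two terminals.
Then every edge between non-terminals can be deleted or contracted so that this remains true.
\end{lemma}

\begin{lemma}\label{WW}\cite{WW}
Suppose that in a finite multigraph every edge cut separating two terminals has at least $10n$ edges.
Then there are edge-disjoint paths between terminals, with no terminals as inner vertices, which form $n$ edge-disjoint spanning trees on the set of terminals when each of them is viewed as an edge.
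\end{lemma}

Let $\mathcal U$ be a family of disjoint vertex sets.
We call $\mathcal U$ \textit{$m$-inseparable} in a graph $H$ if for every bipartition of $\mathcal U$ there are $m$ disjoint paths in $H$ between the unions of the two classes.
Given non-trivial paths with endvertices in $\bigcup\mathcal U$, their \textit{quotient} on $\mathcal U$ is the multigraph with vertex set $\mathcal U$ in which each path is an edge between the sets containing its endvertices.
The inner vertices of the paths may lie anywhere.

\section{Theorem}

Let us first see why the excluded graph has to be a star.
Both $K_{n,n+1}$ and the graph obtained from it by making the smaller class complete are $n$-connected and not Hamiltonian.
A common induced subgraph of these two graphs is edgeless or a star.
Hence Theorem~\ref{main} fails if we exclude any other graph.

From now on we fix $r\geq3$.
Our first lemma is a version of Lemma~\ref{WW} for vertex-disjoint paths.

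\begin{lemma}\label{connect}
For every $n$ there is an integer $f(n)\geq n$ with the following property.
If a finite family $\mathcal U$ is $f(n)$-inseparable in a $K_{1,r+1}$-free graph $H$, then $H$ contains disjoint paths whose quotient on $\mathcal U$ is the union of $n$ edge-disjoint spanning trees.
\end{lemma}

\begin{proof}
We may assume that $H$ is finite and $|\mathcal U|\geq2$.
For each $U\in\mathcal U$ add a terminal adjacent to $U\cap V(H)$.
No set of fewer than $f(n)$ vertices of $H$ separates two terminals.
Applying Lemma~\ref{HO} as long as possible, we find disjoint connected induced subgraphs of $H$ such that, for every bipartition of the terminals, at least $f(n)$ of them have neighbours in both classes.

Take a normal spanning tree in each of these subgraphs.
The children of a vertex are independent, so these trees have maximum degree at most $r+1$.
To every vertex that lies in some $U\in\mathcal U$ attach a new leaf labelled $U$.
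Discard the trees with fewer than two labelled leaves.
Of every other tree keep the smallest subtree containing its labelled leaves, root it at a non-leaf, and suppress the vertices with exactly one child.
We obtain a rooted forest in which every leaf is labelled and every other vertex, called \textit{inner}, has between $2$ and $\Delta:=r+2$ children.
Define the \textit{strength} of such a forest as the least size of an edge cut separating two terminals after each leaf has been identified with the terminal of its label.
Our forest has strength at least $f(n)$.

Consider any such forest, of strength $\lambda$ say, and an independent set $I$ of inner vertices.
Put $q:=\lfloor\lambda/(2\Delta)\rfloor$.
We show that edges between vertices of $I$ and their children can be deleted so that every vertex of $I$ keeps exactly two children and the strength remains at least $q/(3\Delta+4)$.

Order the children of every vertex.
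Call an edge \textit{optional} if it joins a vertex of $I$ to a child other than its first.
For every vertex $x$ we define a path $D_x$ from $x$ to a leaf.
If $x$ is a leaf, then $D_x$ is trivial.
If $x\notin I$ is inner, then $D_x$ goes to the second child of $x$ and afterwards always to the first child.
If $x\in I$, then $D_x$ goes to the first child $y$ of $x$ and continues along $D_y$.
These paths contain no optional edge.
Those with $x\notin I$ are edge-disjoint, so every edge lies on at most three of the paths $D_x$.

Identify every vertex $x$ with the terminal at which $D_x$ ends.
The resulting multigraph is $\lambda$-edge-connected.
Hence the matroid whose bases are the unions of $q$ edge-disjoint spanning trees of this multigraph has $\Delta$ disjoint bases.
Partition the edges into classes, where the optional edges at a vertex of $I$ form one class and all other classes are singletons.
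Any $j$ classes contain at most $\Delta j$ edges, and thus at most $j$ edges of some base.
By the matroid intersection theorem some base has at most one edge in each class.
Keep exactly one edge of each class, including all edges of this base.
For every edge $xy$ of the base, $D_x$, $xy$ and $D_y$ form a walk between the two corresponding terminals, and every edge lies on at most $1+3(\Delta+1)$ of these walks.
A cut separating two terminals meets at least $q$ of the walks.
This gives the stated strength.

We apply this reduction first to the inner vertices of even depth and then to those of odd depth, measuring depth in the original forest.
If $f(n)$ is large enough, the result has strength at least $10n$.
As its inner vertices have degree at most $3$, the paths provided by Lemma~\ref{WW} meet only in terminals.
Removing the terminals and undoing the suppressions yields the desired paths in $H$.
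\end{proof}

We now fix the constants
\begin{align*}
a&:=f(2), & c_1&:=f(b)+(r+7b)(a+2),\\
b&:=2a\cdot4^a+a, & c_2&:=c_1+2a+b,\\
s&:=rc_3+2a^2r^2+1, & c_3&:=f(a+1)+a+(r+2b+8)c_2.
\end{align*}
Let $\rho$ be the Ramsey number $R(r,s+1)$ and put $k:=\rho+(s+1)^2\rho^2$.
For the rest of the paper $G$ is a $k$-connected locally finite $K_{1,r}$-free graph.

\begin{lemma}\label{cells}
$V(G)$ can be partitioned into cliques with between $s$ and $s+2$ vertices.
\end{lemma}

\begin{proof}
Any $\rho$ neighbours of a vertex contain a clique of size $s+1$.
Take a maximal set of disjoint cliques of size $s+1$.
Then every vertex has fewer than $\rho$ uncovered neighbours.
So every uncovered vertex has neighbours in at least $(s+1)\rho^2$ of the cliques, while each clique has fewer than $(s+1)\rho$ uncovered neighbours.
By Hall's theorem we can assign to every uncovered vertex $v$ a set of $\rho$ cliques containing neighbours of $v$, so that no clique is assigned twice.
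Pick a neighbour of $v$ in each of them.
Some $s+1$ of these form a clique with $v$, which we take as a new class.
Each of the old cliques loses at most one vertex.
\end{proof}

Fix such a partition and call its classes \textit{cells}.
For a set $X$ of cells we write $V(X)$ for their union, and we say that the vertices of $V(X)$ lie in $X$.
A \textit{region} is a set $X$ of cells such that only finitely many edges leave $V(X)$.
Finite unions and differences of regions are regions.
In quotients we identify $X$ with $V(X)$.

The letter $Z$ always denotes a finite set of vertices, to be thought of as already used.
A non-empty set $X$ of cells is \textit{$m$-solid in $G-Z$} if for every bipartition of $X$ there is a matching of size $m$ in $G-Z$ between the two classes.
A single cell is always $m$-solid.
The union of two disjoint $m$-solid sets with a matching of size $m$ between them is $m$-solid, and after deleting $j$ further vertices an $m$-solid set is still $(m-j)$-solid.
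We shall use two more properties of a set $X$ that is $m$-solid in $G-Z$.
\begin{enumerate}
\item[(S1)] If $|S|<m$, then $G[V(X)]-Z-S$ has at most one component.
\item[(S2)] If $m\geq f(n)$ and $F\subseteq X$ is finite with $|F|\geq2$, then $G[V(X)]-Z$ has $n$ disjoint connected subgraphs each of which meets every cell in $F$.
\end{enumerate}
For (S1), note that every cell meets at most one component.
If there were two components, $S$ would cover all edges of $G-Z$ between the cells meeting the first and the other cells of $X$.
In (S2) every cell of $X$ has at least $m$ vertices outside $Z$.
So $F$ is $m$-inseparable in $G[V(X)]-Z$ by (S1), and each of the $n$ trees from Lemma~\ref{connect} yields one subgraph, since cells are cliques.

An \textit{$m$-splitting} of $X$ in $G-Z$ is a partition obtained from $\{X\}$ in finitely many steps, each of which splits a part into two sets with no matching of size $m$ between them in $G-Z$.
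Any non-empty subfamily of an $m$-splitting is an $m$-splitting of its union.

\begin{lemma}\label{split}
Let $X_1,\dots,X_p$ be an $m$-splitting of $X$ in $G-Z$, where $m\leq c_3$.
\begin{enumerate}
\item[(i)] Some $X_i$ has no matching of size $rm$ to $X\setminus X_i$ in $G-Z$.
\item[(ii)] If $X$ is a region and $p\geq2$, then all $X_i$ are regions and
\[(2a^2r^2+1)\,p\leq r\big(|Z|+|N(V(X))|\big).\]
\end{enumerate}
\end{lemma}

\begin{proof}
By K\"onig's theorem some set $S$ with $|S|<mp$ covers all edges of $G-Z$ between different parts.
No edge joins two of the sets $V_i:=V(X_i)\setminus(S\cup Z)$, so every vertex has neighbours in at most $r-1$ of them.
For a vertex set $S'$ let $S'_i$ consist of its vertices that lie in $X_i$ or have a neighbour in $V_i$.
Then $\sum_i|S'_i|\leq r|S'|$.

For $S'=S$ the set $S'_i$ covers all edges of $G-Z$ between $X_i$ and $X\setminus X_i$, which gives (i).
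For $S'=S\cup Z\cup N(V(X))$ it covers all edges of $G$ leaving $V(X_i)$.
So $X_i$ is a region, and $|S'_i|\geq s$ because $G$ is $s$-connected and cells have at least $s$ vertices.
Thus $sp\leq r(c_3p+|Z|+|N(V(X))|)$.
\end{proof}

By (ii) a region cannot be split indefinitely.
So every non-empty region has an $m$-splitting into $m$-solid regions.
These are its maximal $m$-solid subsets, and we call them its \textit{$m$-components} in $G-Z$.

The next lemma is modelled on the sparse certificates of Nagamochi and Ibaraki~\cite{NI}.

\begin{lemma}\label{cert}
Let $X$ be $a$-solid in $G-Z$ and partitioned into $p\geq2$ parts.
Then some set of at most $2a^2r(p-1)$ vertices of $V(X)\setminus Z$ spans a matching of size $a$ across every bipartition of the set of parts.
\end{lemma}

\begin{proof}
For $i=1,\dots,a$ let $M_i$ be the multigraph on the parts formed by the edges of $G[V(X)]-Z$ that share no endvertex with an edge of $F_1\cup\dots\cup F_{i-1}$, and let $F_i$ be a maximal forest in $M_i$.
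Let $S$ be the set of endvertices of edges of $F_1\cup\dots\cup F_{a-1}$.
For a component $K$ of $M_a$ let $V_K$ be the set of vertices outside $Z\cup S$ that lie in its parts.
No edge joins two of these sets, so every vertex has neighbours in at most $r-1$ of them.
For all $v\in S$ and all $K$ mark $a$ neighbours of $v$ in $V_K$, or all of them if there are fewer.
We take the marked vertices and the endvertices of the edges of $F_1\cup\dots\cup F_a$.
Their number is at most $2a(p-1)(1+a(r-1))\leq2a^2r(p-1)$.

If $F_a$ crosses a given bipartition, then so does every $F_i$, and we have our matching.
Otherwise take any matching of size $a$ across it in $G-Z$.
Each of its edges has an endvertex in $S$.
If the other endvertex is an unmarked vertex of some $V_K$, we replace it with a marked neighbour in $V_K$ that is not used by the other $a-1$ edges.
\end{proof}

Paths that join solid regions use up vertices and may thereby destroy their solidity.
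The following lemma shows that the damage can be repaired in finitely many rounds.
Its last step is Jaeger's argument with two spanning trees~\cite{jaeger}.
We say that a quotient \textit{fits} a finite vertex set $T$ if it is connected and the degree of each of its vertices $U$ is congruent to $|U\cap T|$ modulo~$2$.

\begin{lemma}\label{refine}
Let $X$ be a non-empty region, $F\subseteq X$ finite, and $T\subseteq V(X)$ of finite even size.
Let $H\supseteq G[V(X)]-Z$ be a $K_{1,r+1}$-free graph with $V(H)\subseteq V(G)\setminus Z$ in which the family $X$ is $a$-inseparable.
Then there are a finite partition $\mathcal X$ of $X$ into regions and a finite set $\mathcal P$ of disjoint paths in $H$ such that
\begin{enumerate}
\item every cell in $F$ forms a part by itself;
\item every part is $c_3$-solid in $G-Z-V(\bigcup\mathcal P)$;
\item the quotient of $\mathcal P$ on $\mathcal X$ fits $T$.
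\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal X_1$ consist of the singletons of $F$ and the $c_3$-components of $X\setminus F$ in $G-Z$.
Obtain $Z_1$ from $Z$ by adding, for every bipartition of $\mathcal X_1$, the vertices of $a$ disjoint paths in $H$ between its classes.
Obtain $\mathcal X_{i+1}$ from $\mathcal X_i$ by replacing every part with its $c_3$-components in $G-Z_i$.
Obtain $Z_{i+1}$ from $Z_i$ by adding, for every part that was split, a set as in Lemma~\ref{cert} for its partition into these components.
We can apply that lemma with the original set $Z$, since all parts are $a$-solid in $G-Z$.

We have $|Z_i|\leq|Z_1|+2a^2r|\mathcal X_i|$.
The parts of $\mathcal X_i$ outside $F$ form a $c_3$-splitting of $X\setminus F$ in $G-Z_i$.
By Lemma~\ref{split}(ii), $(2a^2r^2+1)|\mathcal X_i|$ therefore exceeds $2a^2r^2|\mathcal X_i|$ by at most a number independent of $i$.
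So $\mathcal X_{i+1}=\mathcal X_i=:\mathcal X$ for some $i$, and all parts of $\mathcal X$ are $c_3$-solid in $G-Z_i$.

The family $\mathcal X$ is $a$-inseparable in $H[Z_i\setminus Z]$.
Indeed, given a bipartition, take the least $j$ for which its classes are unions of parts of $\mathcal X_j$.
If $j=1$, we find the required paths in $Z_1$.
Otherwise the bipartition splits a part of $\mathcal X_{j-1}$, and the set added to $Z_j$ for that part spans a matching of size $a$ across it.
As $a=f(2)$, Lemma~\ref{connect} gives disjoint paths in $H[Z_i\setminus Z]$ that form two edge-disjoint spanning trees on $\mathcal X$.
Let $\mathcal P$ consist of the first tree and those edges of the second that are needed to correct the parities.
\end{proof}

A \textit{chain} from a vertex $u$ to another vertex $v$ is a finite sequence of distinct vertices and disjoint non-empty regions, its \textit{stops}, which begins with $u$ and ends with $v$, and in which any two consecutive stops are either adjacent vertices or a region and a vertex lying in it.
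The two stops next to a region are its \textit{gates}.
Other vertex stops may lie in the region too.
Chains are \textit{disjoint} if they share no vertex stop and their regions are disjoint.
Given $Z$ and a chain or a finite set of disjoint chains $W$, let $Z_W$ be the union of $Z$ with the set of vertex stops of $W$.
We call $W$ \textit{$m$-good} if each of its regions, with gates $g$ and $g'$ say, is $m$-solid in $G-(Z_W\setminus\{g,g'\})$.

Let $W$ be $m$-good, and let $J$ be a region that is disjoint from the regions of $W$ and $m$-solid in $G-Z_W$.
Consider an edge $wu$ of $G-Z$ with $w\in V(J)$ and $u\notin V(J)$.
If $w$ is a stop, we say that the edge \textit{touches} $w$.
If $u$ is a stop but $w$ is not, it touches $u$.
If neither is a stop and $u$ lies in a region of $W$, it touches this region.
Otherwise it touches nothing.

Suppose that the edges of a matching of this kind touch eight different stops of one chain.
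Delete all stops strictly between the first and the last of these eight.
In their place insert $J$, and join it to both of them along the corresponding edges.
In the three cases above this needs no further stop, the stop $w$, or the stops $w$ and $u$, respectively.
We call this a \textit{shortcut through $J$}.
It removes at least six stops and adds at most five.
The result is again $m$-good, because every new vertex stop is a gate of the region in which it lies, and every old gate of a surviving region remains its gate or is deleted.

\begin{lemma}\label{cover}
Let $X$ be a region that is $c_1$-solid in $G-Z$, and let at least one and at most $b$ disjoint pairs of vertices in $Z\cap V(X)$ be given.
Then the pairs can be joined by a set $W$ of disjoint chains whose other vertex stops lie in $V(X)\setminus Z$ and whose regions partition $X$ and are $a$-solid in $G-Z_W$.
\end{lemma}

\begin{proof}
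Put $m:=a+2$.
Consider the $m$-good sets $W$ of disjoint chains that join the pairs, have their other vertex stops in $V(X)\setminus Z$ and have their regions inside $X$.
One without regions exists by (S2), or trivially if all pairs lie in one cell.
Let $X'$ be the set of cells of $X$ in no region of $W$.
Choose $W$ with as few stops as possible and, subject to this, so that $X'$ has as few $m$-components in $G-Z_W$ as possible.
If $X'=\emptyset$, we are done.
If $X'=X$ is $m$-solid in $G-Z_W$, we replace one chain, from $u$ to $v$ say, with $u,X,v$ and are done as well.

Otherwise Lemma~\ref{split}(i) gives an $m$-component $J\neq X$ of $X'$ with no matching of size $rm$ to $X'\setminus J$ in $G-Z_W$.
Take a matching of size $c_1$ from $J$ to $X\setminus J$ in $G-Z$.
Fewer than $rm$ of its edges touch nothing.
Fewer than $m$ touch any one region, as otherwise we could add $J$ to that region and reduce the number of $m$-components.
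At most one touches any vertex stop.
Since $c_1\geq(r+7b)m$, more than $7b$ stops are touched, and eight of them belong to one chain.
A shortcut through $J$ contradicts the choice of $W$.
\end{proof}

We also need to know that behind a small separator only a bounded part of a clique matters for connectivity.
The proof uses the standard device of choosing a linkage with few edges outside a given subgraph.

\begin{lemma}\label{fan}
Let $H$ be a graph, $S$ a set of fewer than $a$ vertices, $K$ the vertex set of a union of components of $H-S$, and $U\subseteq K\cup S$ a clique.
Let disjoint connected subgraphs of $H$, called \emph{legs}, be given, each with exactly one vertex in $U$.
Then there is a set $D\subseteq K$ containing all but at most $b$ vertices of $U$ and all but at most $b$ of the legs with the following property.
Any two disjoint vertex sets outside $K$ that are joined by $a$ disjoint paths in $H$ are so joined in $H-D$.
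\end{lemma}

\begin{proof}
In every leg fix a spanning tree rooted at its vertex in $U$.
Call the edges of these trees and the edges inside $U$ \textit{cheap}, and all other edges \textit{expensive}.
There are at most $4^a$ pairs $(S',S'')$ of subsets of $S$ for which $H[K\cup S]$ contains a \textit{linkage}, that is, a set of disjoint paths whose first vertices form $S'$ and whose last vertices form $S''$.
For each pair choose a linkage with as few expensive edges as possible and, subject to this, with as few vertices as possible.

Each path of such a linkage has at most two vertices in $U$.
In every leg met by the linkage select a vertex of the linkage that is closest to the root in the tree.
Suppose that one path contains three selected vertices $y_1,y_2,y_3$ in this order.
Its segment from $y_1$ to $y_3$ has an expensive edge, since otherwise it would contain all three roots.
We can replace this segment with the cheap path from $y_1$ to $y_3$ through the roots of their legs, a contradiction.
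So each linkage meets at most $2a$ legs and at most $2a$ vertices of $U$.

Let $D$ consist of all vertices of $K$ on none of the chosen linkages.
As every leg that avoids $S$ lies in $K$, the set $D$ contains all but at most $2a\cdot4^a+a=b$ of the legs, and likewise of the vertices of $U$.
Now take $a$ disjoint paths directed from one set outside $K$ to another.
Their maximal subpaths in $H[K\cup S]$ form a linkage for some pair $(S',S'')$.
Replace it with the linkage chosen for this pair.
We obtain a finite digraph in $H-D$ with the same sources and sinks in which all in- and out-degrees are at most~$1$.
It contains the required paths.
\end{proof}

Lemma~\ref{cover} separates a bounded number of passages through a region.
The next lemma, which is the core of the proof, separates one passage from arbitrarily many others.

\begin{lemma}\label{peel}
Let $Y$ be a region that is $c_3$-solid in $G-Z$.
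Let $t,t'\in Z\cap V(Y)$ be distinct, and let $T\subseteq V(Y)$ be non-empty and of finite even size.
Then there are a chain from $t$ to $t'$ with its regions inside $Y$, a partition $\mathcal X$ of the rest of $Y$ into finitely many regions, and a finite set $\mathcal P$ of disjoint paths in $G$ such that
\begin{enumerate}
\item the paths avoid the vertex stops of the chain, and their vertices and the vertex stops other than $t,t'$ lie in $V(Y)\setminus Z$;
\item the regions of the chain and of $\mathcal X$ are $a$-solid after deleting $Z$, the vertex stops and the vertices of the paths;
\item $T$ lies in the regions of $\mathcal X$, and the quotient of $\mathcal P$ on $\mathcal X$ fits $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_0$ be the set of cells meeting $T$.
Consider a $c_2$-good chain $W$ from $t$ to $t'$ whose other vertex stops lie in $V(Y)\setminus Z$ and whose regions lie in $Y\setminus A_0$.
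Suppose that in each of its regions at most $b$ vertices outside $Z_W$ have been designated as \textit{ports}.
Let $Y_W$ be the set of cells of $Y$ in no region of $W$.
Let $H_W$ be the subgraph of $G$ induced by $V(Y_W)\setminus Z_W$ and all ports, with edges added so that the ports of each region form a clique.
Every vertex lies in at most one of these cliques, so $H_W$ is $K_{1,r+1}$-free.
We call $W$ with its ports a \textit{route} if any two cells of $A_0$ are joined by $a$ disjoint paths in $H_W$.

There is a route without regions.
If $T\cup\{t,t'\}$ lies in one cell, take the edge $tt'$.
Otherwise apply (S2) with $n=a+1$ to the cells meeting this set, and join $t$ to $t'$ through one of the subgraphs.

Choose a route $W$ with as few stops as possible and, subject to this, so that $Y_W$ has as few $c_2$-components in $G-Z_W$ as possible.
We call these components \textit{parts} and write $H:=H_W$.
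Call two cells of $Y_W$ \textit{equivalent} if they are equal or joined by $a$ disjoint paths in $H$.
Since cells are cliques, Menger's theorem shows that this is an equivalence relation.
Each part lies in a single class by (S1).
So the class $A$ containing $A_0$ is a union of parts and hence a region.
Call the other parts \textit{minor}.
If fewer than $a$ vertices separate two cells in $H$, then they also separate any two cells equivalent to these.
Therefore:
\begin{enumerate}
\item[$(\ast)$] Every minor part is separated from $A$ in $H$ by fewer than $a$ vertices.
\end{enumerate}
We say that a minor part is \textit{anchored} at a region of $W$ if there is a matching of size $c_2$ between them in $G-Z_W$.

\begin{claim}
Every minor part is anchored at some region of $W$.
\end{claim}

Suppose not.
By Lemma~\ref{split}(i) some unanchored minor part $J$ has no matching of size $rc_2$ in $G-Z_W$ to the union of the other unanchored minor parts.
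Let $S$ be a separator for $J$ as in $(\ast)$, and let $K$ be the vertex set of the components of $H-S$ that meet $V(J)$.
Then $K$ avoids $V(A)$.
Let $H^+$ arise from $H$ by making $U:=V(J)\setminus Z_W$ a clique.
Lemma~\ref{fan} applies to $H^+$, $S$, $K$ and $U$.

Take a matching of size $c_3$ from $J$ to $Y\setminus J$ in $G-Z$ and discard the edges that meet $S$.
Each remaining edge either touches a stop of $W$ or lies in $H[K]$, and in the second case it leads to another minor part.
Fewer than $rc_2$ edges lead to unanchored parts.
Fewer than $c_2$ lead to any one part, since parts are maximal $c_2$-solid sets.
Fewer than $c_2$ touch any one stop, since $J$ is unanchored.
As $c_3\geq a+(r+2b+8)c_2$, the edges lead to $b+1$ different anchored parts or touch $b+8$ different stops.

In the first case choose one edge $wu$ with $w\in V(J)$ for each of these $b+1$ parts $J'$, and let $w$ and $V(J')\setminus Z_W$ form a leg.
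It is connected by (S1).
By Lemma~\ref{fan}, for one such $J'$ any two cells of $A_0$ are joined by $a$ disjoint paths in $H^+-V(J')$.
The same holds in $H-V(J')$, because by (S1) the vertices of $U$ remain connected in this graph after the deletion of fewer than $a$ vertices.
Add $J'$ to a region at which it is anchored, and keep the ports.
This gives a route with the same number of stops and fewer parts, a contradiction.

In the second case choose one edge $wu$ with $w\in V(J)$ for each of the $b+8$ stops.
If $w$ is not a stop, let the endvertices of this edge that belong to $H$ form a leg.
Let $D$ be the set given by Lemma~\ref{fan}.
At least eight of the chosen edges have no leg or have their leg in $D$.
Use these for a shortcut through $J$, obtaining a $c_2$-good chain $W'$.
No new vertex stop lies in $H^+-D$.
As the ports of $J$ take $U\setminus D$, and as the ports of the surviving regions take their old ports outside $D$.
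Then $H_{W'}$ contains $H^+-D$, except for the added edges between ports of deleted regions.
A deleted region $X$ is $(c_2-2)$-solid in $G-Z_W$, and $H_{W'}$ contains $G[V(X)]-Z_W$.
So by (S1) its old ports remain connected in $H_{W'}$ after the deletion of fewer than $a$ vertices.
Hence $W'$ is a route with fewer stops than $W$.
This contradiction proves the claim.

\medskip
Apply Lemma~\ref{refine} to $A$, $T$ and $H$, with $F=\emptyset$ and with $Z_W$ in place of $Z$.
We obtain a partition of $A$ and disjoint paths in $H$ whose quotient fits $T$.
It remains to incorporate the minor parts and to get rid of the added edges.

Call the minor parts and the regions of $W$ \textit{pockets}.
Temporarily make every pocket a clique, and replace each of our paths with a shortest path between the same endvertices that uses only vertices of the old one.
Now every path meets every pocket in at most two vertices.
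If it meets it in two, then these are consecutive, and we call them a \textit{jump} in this pocket.
All other edges of the paths are edges of $G$.
Let $Z^*$ be the union of $Z_W$ with the vertex sets of the paths.

By $(\ast)$ fewer than $a$ of the paths meet any given minor part.
So a minor part contains fewer than $a$ jumps and fewer than $2a$ vertices of the paths, and it is $c_1$-solid in $G-Z^*$.
To every minor part with a jump we apply Lemma~\ref{cover}, with $Z^*$ in place of $Z$ and the jumps as pairs.
Every minor part without a jump is added to a region at which it is anchored.
An original region of $W$ contains at most $b$ vertices of the paths, namely ports.
So in $G-Z^*$ it is $(c_2-b-2)$-solid and has a matching of size $c_2-b-2a=c_1$ to each part added to it.
Thus the enlarged regions are $c_1$-solid in $G-Z^*$.
We apply Lemma~\ref{cover} to each of them, the pairs being its jumps and its two gates.
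These are at most $b/2+1\leq b$ pairs.

Replace every region of $W$ and its gates with the new chain between these gates.
This is the required chain from $t$ to $t'$.
Replace every jump with its new chain as well.
The regions of these latter chains and the parts of our partition of $A$ form $\mathcal X$, and the paths between consecutive regions form $\mathcal P$.
The quotient of $\mathcal P$ on $\mathcal X$ is a subdivision of the quotient obtained from Lemma~\ref{refine}, so (3) holds.
The applications of Lemma~\ref{cover} took place in disjoint regions outside $A$, which gives (1) and (2).
\end{proof}

We shall approximate the Hamilton circle by Euler tours of finite multigraphs whose vertices are regions and whose edges are paths in $G$.
As in~\cite{GH}, only finitely many edges are fixed at any time.
Lemma~\ref{refine} makes the regions shrink towards the ends, but a tour may then pass through a region many times.
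Lemma~\ref{peel} lets us give every passage regions of its own, and this ensures that in the limit no end is visited twice.

A \textit{frame} consists of a partition of the set of all cells into finitely many regions, its \textit{pieces}, and a non-empty finite set of disjoint non-trivial paths in $G$, its \textit{threads}, such that
\begin{itemize}
\item every piece is $a$-solid after deleting the vertices of all threads;
\item the quotient of the threads on the pieces is connected and has even degrees.
\end{itemize}
Let $R$ be a union of pieces.
A thread \textit{leaves} $R$ if exactly one of its endvertices lies in $R$.
Another frame is a \textit{refinement inside $R$} if it is obtained by partitioning pieces contained in $R$, every old thread is a subpath of a new thread, and every new edge of a thread joins two vertices of the same old piece contained in $R$.

We can apply Lemma~\ref{refine} to a piece $X$, taking for $Z$ the vertices of all threads, for $T$ their endvertices in $X$, and $H=G[V(X)]-Z$.
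Adding the resulting paths as threads gives a refinement inside $X$ whose new pieces are $c_3$-solid after deleting all threads.
We call this \textit{refining $X$}.

\begin{lemma}\label{separate}
Let $R$ be the union of some but not all pieces of a frame.
Then there is a refinement inside $R$ in which $R$ is partitioned into unions of pieces each of which is left by exactly two threads.
\end{lemma}

\begin{proof}
The number of threads leaving $R$ is positive and even, and we use induction on it.
Suppose that it is at least $4$.
First refine all pieces in $R$, and let $Q$ be the quotient of the resulting frame.
Consider a segment of an Euler tour of $Q$ from a thread $e_0$ on which it enters $R$ to the next thread on which it leaves $R$.
Among the edges of this segment we find a trail $e_0Y_1e_1\dots Y_ne_n$ with distinct pieces $Y_i\subseteq R$ that ends with that leaving thread.
Let $Q'$ arise from $Q$ by replacing the edges $e_0,\dots,e_n$ with a single edge $e^*$ between the pieces outside $R$ at which $e_0$ and $e_n$ end.
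The rest of the tour shows that all pieces outside $R$ lie in one component $Q''$ of $Q'$.
Every other component of $Q'$ contains some $Y_i$.

Each $Y_i$ in $Q''$ contains a positive even number of endvertices of threads besides those of $e_{i-1}$ and $e_i$.
Apply Lemma~\ref{peel} to it, with these further endvertices as $T$ and those of $e_{i-1}$ and $e_i$ as $t$ and $t'$.
Replace the piece $Y_i$ with the regions obtained, and add the paths of $\mathcal P$ as threads.
The threads $e_0,\dots,e_n$, the chains obtained and the pieces $Y_i$ outside $Q''$ combine to a single chain.
Replace $e_0,\dots,e_n$ with the maximal paths formed by consecutive vertex stops of this chain.
These are non-trivial, since each contains $e_0$ or has its endvertices in different pieces.

The new quotient arises from $Q'$ in two steps.
Each $Y_i$ in $Q''$ is replaced with a connected multigraph in a way that keeps all degrees even.
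Then $e^*$ is replaced with a trail through the regions of the chain, which visits every component of $Q'$ other than $Q''$.
So we have a frame, and it is a refinement inside $R$.
Let $R_2$ be the union of the regions of the chain and of the components other than $Q''$, and put $R_1:=R\setminus R_2$.
No thread joins $R_1$ to $R_2$.
The set $R_2$ is empty or left by exactly two threads, while $R_1$ is left by two threads fewer than $R$ was.
We finish by applying the induction hypothesis to $R_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $e$ be an edge of $G$, and let $x_1,x_2,\dots$ be a sequence containing every cell.
Call a piece \textit{trivial} if it consists of a single cell.
Since $G$ is $s$-connected, the set of all cells is $s$-solid in $G$.
Hence there is a frame $\mathcal F_0$ with one piece and the single thread $e$.
We obtain $\mathcal F_n$ from $\mathcal F_{n-1}$ in three steps.
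\begin{enumerate}
\item Refine the non-trivial pieces so that $x_n$ and all cells meeting a thread of $\mathcal F_{n-1}$ become trivial pieces.
\item Apply Lemma~\ref{separate} in turn to each non-trivial piece $R$ of the frame obtained in (1).
\item As long as some trivial piece has degree at least $4$ in the quotient, take two threads that are consecutive at this piece in an Euler tour, and join them by the edge between their corresponding endvertices in this cell.
\end{enumerate}
All these steps are refinements.
There are at least two cells, so from the first step on there are at least two pieces.

A cell $x$ that forms a trivial piece of some $\mathcal F_n$ contains exactly two endvertices of threads, and no later step adds an edge at a vertex of $x$.
Let $P_x$ be a path in the clique $x$ between these two endvertices whose inner vertices are exactly the vertices of $x$ on no thread.
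It is not itself a thread, because the quotient is connected.
Let $C$ be the union of all threads of all frames and of all paths $P_x$.
Then $C$ is a $2$-regular spanning subgraph of $G$ containing $e$.
Every frame that occurs in the construction has the following property.
\begin{enumerate}
\item[$(\ast\ast)$] Every edge of $C$ that is not on a thread joins two vertices of the same piece, neither of which is an inner vertex of a thread.
\end{enumerate}

We show that $C$ meets every non-empty finite cut in a positive even number of edges.
Choose $n\geq1$ so that every cell incident with an edge of the cut is a trivial piece of $\mathcal F_n$.
Each non-trivial piece induces a connected subgraph of $G$ and therefore lies on one side of the cut.
Follow an Euler tour of the quotient along the threads, and pass through every trivial piece $\{x\}$ along $P_x$.
We traverse every edge of $C$ in the cut exactly once and change sides nowhere else.
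We also visit all vertices of trivial pieces, and hence both sides.
This proves the assertion.
By Lemma~\ref{top} the closure $\overline C$ of $C$ is arc-connected and contains a circle $D$ through $e$.

Suppose for a contradiction that some vertex $v$ does not lie on $D$.
Take an arc in $\overline C$ from $v$ to $D$ that meets $D$ only in its last point.
As $C$ is $2$-regular, this point is an end $\omega$.
Let $w$ be a vertex on $D$, and choose $n$ so that the cells of $v$ and $w$ are trivial pieces of $\mathcal F_{n-1}$.
After step (1) of the construction of $\mathcal F_n$, the end $\omega$ lives in some piece $R$, which is non-trivial.
Consider the frame obtained right after Lemma~\ref{separate} has been applied to $R$.
There $\omega$ lives in a union $R'\subseteq R$ of pieces that is left by exactly two threads.

Let $B$ consist of the vertices in $R'$ that lie on no thread, all vertices of the threads with both endvertices in $R'$, and the endvertices in $R'$ of the two threads leaving $R'$.
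The set $B$ differs from $V(R')$ in finitely many vertices.
So the edges leaving $B$ form a finite cut, and $\omega$ lives in $B$.
By $(\ast\ast)$ this cut contains only two edges of $C$.
The threads of $\mathcal F_{n-1}$ are still threads of the present frame, and their endvertices lie outside $R$ by (1).
Each of $v$ and $w$ lies outside $R$, and lies on one of these threads or on no thread at all.
Hence $v,w\notin B$.

The arc from $v$ to $\omega$ and the two arcs from $w$ to $\omega$ in $D$ are edge-disjoint.
By Lemma~\ref{top}(iii) each of them contains an edge of $C$ that leaves $B$, a contradiction.
So $D$ contains every vertex and is a Hamilton circle through $e$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} R.~C. Brewster and D.~Funk, \textit{On the hamiltonicity of line graphs of locally finite, 6-edge-connected graphs}, J. Graph Theory 71 (2012).

\bibitem{CK} C.~Chekuri and N.~Korula, \textit{A graph reduction step preserving element-connectivity and applications}, arXiv:0902.2795.

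\bibitem{DMP} M.~DeVos, J.~McDonald and I.~Pivotto, \textit{Packing Steiner trees}, arXiv:1307.7621.

\bibitem{diestel_buch} R.~Diestel, \textit{Graph Theory}, 5th ed., Springer, 2017.

\bibitem{diestel_arx} R.~Diestel, \textit{Locally finite graphs with ends: a topological approach}, arXiv:0912.4213.

\bibitem{agelos} A.~Georgakopoulos, \textit{Infinite Hamilton cycles in squares of locally finite graphs}, Adv. Math. 220 (2009).

\bibitem{GH} J.~P. Gollin and K.~Heuer, \textit{Infinite end-devouring sets of rays with prescribed start vertices}, arXiv:1704.06577.

\bibitem{HLP} M.~Hamann, F.~Lehner and J.~Pott, \textit{Extending cycles locally to Hamilton cycles}, Electron. J. Combin. 23 (2016), P1.49.

\bibitem{heuer} K.~Heuer, \textit{A sufficient condition for Hamiltonicity in locally finite graphs}, European J. Combin. 45 (2015).

\bibitem{HS} K.~Heuer and D.~Sarikaya, \textit{Forcing Hamiltonicity in locally finite graphs via forbidden induced subgraphs I, II}, arXiv:2006.09160 and arXiv:2006.09166.

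\bibitem{HO} H.~R. Hind and O.~Oellermann, \textit{Menger-type results for three or more vertices}, Congr. Numer. 113 (1996).

\bibitem{JW} B.~Jackson and N.~C. Wormald, \textit{$k$-walks of graphs}, Australas. J. Combin. 2 (1990).

\bibitem{jaeger} F.~Jaeger, \textit{A note on sub-Eulerian graphs}, J. Graph Theory 3 (1979).

\bibitem{KV} T.~Kaiser and P.~Vr\'ana, \textit{Hamilton cycles in line graphs of 3-hypergraphs}, arXiv:2201.13115.

\bibitem{lehner} F.~Lehner, \textit{On spanning tree packings of highly edge connected graphs}, J. Combin. Theory Ser. B 105 (2014).

\bibitem{NI} H.~Nagamochi and T.~Ibaraki, \textit{A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph}, Algorithmica 7 (1992).

\bibitem{ryjacek} Z.~Ryj\'a\v{c}ek, \textit{On a closure concept in claw-free graphs}, J. Combin. Theory Ser. B 70 (1997).

\bibitem{WW} D.~B. West and H.~Wu, \textit{Packing of Steiner trees and $S$-connectors in graphs}, J. Combin. Theory Ser. B 102 (2012).

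\bibitem{tough} \textit{A proof of Chv\'atal's toughness conjecture and cycles of consecutive lengths}, preprint, arXiv:2612.22466.

\end{thebibliography}

\end{document}
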